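# Short Monotone Paths from Every Vertex of a Smoothed Linear Program

Claude

*Autonomous unpublished manuscript*

**Abstract.** Smoothed analysis shows that the simplex method is efficient on a randomly perturbed linear program when it starts from a suitably generated vertex. These guarantees do not cover all of the exponentially many vertices. For a start chosen after the perturbation, it has not been known whether a short improving path to the optimum exists.

We prove that it does. With high probability, every vertex of a Gaussian-perturbed polytope is joined to the optimum by a polynomially long edge path along which the objective strictly increases. A randomized pivot rule finds such a path in polynomial time. This establishes the monotone form of the polynomial Hirsch conjecture in the smoothed model. The proof attributes each obstruction on a shadow path to one or two facets, keeps those facets tight, and shows that few facets are lost in this way.

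## 1 Introduction

The simplex method moves along edges of a polytope while improving a linear objective. Whatever the pivot rule, it needs at least as many steps as the shortest improving, or *monotone*, path from its starting vertex. Whether this length is always polynomial is the monotone form of the polynomial Hirsch conjecture. The known general bounds are quasi-polynomial (Kalai, 1992).

Spielman and Teng (2004) showed that a small Gaussian perturbation of the constraints makes one version of the method run in polynomial time. Their analysis and its successors generate the starting vertex as part of the algorithm. A vertex supplied from elsewhere may depend on the perturbation in any way. Such a vertex is hard to analyze because, among exponentially many vertices, even exponentially unlikely degeneracies can occur.

In this paper, we give a polynomial bound that holds for all starting vertices at once. Section 2 states the result and compares it with earlier work. Section 3 presents the pivot rule and its analysis, and Section 4 concludes. Two technical lemmas are proved in the Appendix.

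## 2 Background and contributions

### 2.1 Smoothed linear programs

Let $n>d\ge1$. We maximize $c^\top x$ over
$$P=\{x\in\mathbb R^d:\ s_j(x):=b_j-a_j^\top x\ge0\ \text{ for all } j\in[n]\}.$$
The rows $\ell_j=(a_j,b_j)$ are independent Gaussian vectors with covariance $\sigma^2I_{d+1}$ and arbitrary means of norm at most one. The objective $c\ne0$ is arbitrary and fixed.

For $Y\subset[n]$, let $A_Y$ be the matrix with rows $a_j^\top$, $j\in Y$, and put
$$X_Y=\{x: s_j(x)=0\text{ for } j\in Y\},\qquad V_Y=\ker A_Y,\qquad F_Y=P\cap X_Y .$$
The data are almost surely in general position. In particular, each vertex has exactly $d$ tight rows, which form its *basis*, and distinct vertices have distinct objective values.

### 2.2 Monotone paths from every vertex

**Theorem 2.1.** *There is an absolute constant $C_0$ such that the following holds. Let $\sigma,\gamma\in(0,1]$ and $T=(2n/(\sigma\gamma))^{C_0}$. With probability at least $1-\gamma$, if $P$ is nonempty and bounded, then for every vertex $v$ of $P$:*

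1. *there is a monotone path from $v$ to the optimum with at most $T$ edges;*
2. *Algorithm 2, started at $v$, finds such a path in at most $T$ arithmetic operations, with probability at least $1-\gamma$ over its own randomness.*

In particular, the entire graph of $P$ has diameter at most $2T$.

### 2.3 Related work and our contributions

For arbitrary polytopes, Kalai and Kleitman (1992) proved a quasi-polynomial diameter bound, and Kalai (1992) proved its monotone counterpart. Liu, Ge and Ye (2026) give a recent refinement of the former. Natura (2026) obtained a polynomial bound for circuit walks, which need not follow edges.

The smoothed bound of Spielman and Teng was improved by Vershynin (2009), Dadush and Huiberts (2020), and Bach and Huiberts (2025), among others. These results concern paths between the optimizers of prescribed or random objectives. The closest work to ours is that of Narayanan, Shah and Srivastava (2022), who point out this limitation. For programs with unit right-hand side, they show that a set of vertices carrying most of a certain curvature measure has polynomial diameter. Theorem 2.1 covers every vertex, and its paths are monotone and efficiently computable.

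Several of our ingredients come from earlier work.

- Random auxiliary objectives drawn from a normal cone appear in Brunsch and Röglin (2013).
- Our count of shadow vertices through large multipliers and large slacks adapts Bach, Black, Huiberts and Kafer (2025) and Bach and Huiberts (2025). See also Kelner and Spielman (2006).
- Estimates near the boundary of a convex set were used for smoothed condition numbers by Dunagan, Spielman and Teng (2011).
- We twice change variables through the optimality conditions, so that a selection event becomes a set of sign constraints and the density acquires a Jacobian. This device is used in selective inference by Tian Harris et al. (2016) and Huang, Panigrahi and Dempsey (2023).

Our contribution is a way to make these estimates uniform over starting vertices. A vertex with at most $k$ improving edges maximizes $c$ on a face $F_U$ with $|U|\le k$, so there are only $n^{O(k)}$ such vertices. When a shadow path behaves badly, we attribute the failure to the noise normal to one or two facets. We then *freeze* those facets, meaning that we keep them tight. The program on the smaller face does not depend on that noise, so the probabilities of successive failures multiply. A second argument of this kind handles ill-conditioned bases. Together they let us reach the optimum of a face of codimension at most $k/2$, where we release all facets and repeat.

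## 3 Method

### 3.1 Some basics

Until the last step of the proof, we use a normalized model. Let $M\ge n$ be an integer larger than a suitable absolute constant. The entries of $A$, $b$ and also $c$ are independent Gaussians with standard deviation $1/M$. The means of $c$ and of each $\ell_j$ have norm at most one. Set
$$k_0=2000,\qquad \eta=M^{-10k_0},\qquad R=M^6,\qquad \mathcal I=[2^{-M^2},2^{M^2}].$$
Let $Q$ be a sufficiently large constant power of $M$, and then let $K$ be a sufficiently large constant power of $Q$. Constants in $O(\cdot)$ are absolute and do not depend on these two choices.

**Lemma 3.1.** *With probability $1-O(1/M)$, if $P$ is nonempty and bounded, then:*

1. *$\|c\|\le2$, all $\|\ell_j\|\le 2$, and $\|x\|\le R$ on $P$;*
2. *nonzero slacks at vertices are at least $2^{-2M}$, and the objective values of adjacent vertices differ by at least $2^{-5M}$;*
3. *if $B$ is the optimal basis of a face $F_U$ with $|U|\le k_0$, then $\|A_B^{-\top}c\|\le K$.*

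For $S,Y\subset[n]$, define the *steepness* of row $l$ by
$$\operatorname{st}(l;S,Y)=\sup\{|a_l^\top z|:\ z\in V_Y,\ \|A_Sz\|\le1\}.$$
It is at most one when $l\in S$, and it cannot increase when $Y$ grows.

### 3.2 Randomized shadow runs

Let $B$ be a set of $d$ rows, and let $Z\subset B$ be the frozen ones. Draw $\theta$ uniformly from $[1,2]^{B\setminus Z}$, and put
$$p=\sum_{j\in B\setminus Z}\theta_js_j,\qquad f_\mu(x)=\mu\,c^\top x-p(x).$$

Let $D\subset[n]\setminus B$ have at most $200$ elements, and suppose that $Y=Z\cup D$ has fewer than $d$ elements. A vertex $x$ of $F_Y$, with basis $Y\sqcup J$, is a *$\kappa$-vertex* if:

- $\operatorname{st}(j;B,Y)\le\kappa$ for all $j\in J$;
- $x$ maximizes $f_\mu$ on $F_Y$ for some $\mu\in\mathcal I$;
- $\max_{j\in B}s_j(x)\in\mathcal I$.

The *leader* of $x$ is the smallest index attaining the last maximum. Its *exit time* is the supremum of those $\mu$ for which it maximizes $f_\mu$. At a finite exit time,
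$$\nabla p-\mu c=\sum_{j\in J}y_j\nabla s_j\quad\text{on }V_Y,\tag{1}$$
where $y\ge0$ and some $y_j=0$.

If $x$ has leader $i$ and $h\in B\setminus Z$, define
$$\varphi_h=s_h-\frac{s_h(x)}{s_i(x)}\,s_i .$$
This function vanishes at $x$. Hence $\varphi_h=\sum_{j\in J}\tau_js_j$ on $X_Y$ for a unique vector $\tau$.

We consider three conditions on a pair $(i,h)\in(B\setminus Z)^2$, where $h=i$ is allowed. The last two refer to every $K$-vertex $x$ with leader $i$ and exit time in $\mathcal I$.

- **(T1)** At most $K^2$ of the $K^2$-vertices have leader $i$.
- **(T2)** $\operatorname{dist}(\tau,\mathbb Ry)\le K^{2/3}$ and $\|\tau\|\le K^3$.
- **(T3)** No $q\in X_Y$ has $s_i(q)=0$ and $\|s_{B\cup J}(q)\|\le K^{-8}s_i(x)$.

The pair is *bad for $(B,Z)$* if, with probability greater than $1/(2n^2)$ over $\theta$, one of these conditions fails for some $D$. Badness depends only on the restriction of the program to $X_Z$.

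> **Algorithm 1: a run from a vertex basis $B$ with frozen set $Z$.**
>
> Draw $\theta$. Start at the vertex $x$ of $B$, with $D=\emptyset$. While $|D|<200$ and $x$ does not maximize $c$ on $F_{Z\cup D}$, repeat these steps.
>
> 1. Let $\mu$ be the exit time of $x$. Move along an edge of $F_{Z\cup D}$ on which $f_\mu$ is constant and $c$ increases. Let $l$ be the row that becomes tight.
> 2. If $\operatorname{st}(l;B,Z\cup D)>K$ and $\max_j\operatorname{st}(j;B,Z\cup D)>K^2$, call $l$ a *contact* and add it to $D$.
> 3. If more than $K^2$ vertices with one leader $i$ have been reached under the current $D$, fail and blame $(i,i)$.
>
> If $x$ maximizes $c$ on $F_{Z\cup D}$, the run succeeds and is called *final*. Otherwise, let $i$ be the leader of $x$. Fail and blame $(i,h)$ if (T2) fails at $x$ for some $h$, or else $(i,i)$ if (T3) fails at $x$. If neither fails, the run succeeds and is *nonfinal*.

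Work on the event of Lemma 3.1. Each finite exit time in a run is the ratio of the changes of $p$ and $c^\top x$ along an edge. The first is at least $2^{-2M}/(4R)$, and the sequence is nondecreasing, so all of them lie in $\mathcal I$. Each vertex reached is therefore a $K^2$-vertex for the current $D$, unless the face has become a point.

The last vertex of a run with $200$ contacts is even a $K$-vertex, with the same exception. Indeed, the second inequality in Step 2 held at the last contact, and hence at all earlier steps. It follows that **a pair that is not bad is blamed with probability at most $1/(2n^2)$**.

The tests (T2) and (T3) ensure that contacts remain steep when measured against the previous basis.

**Lemma 3.2.** *Suppose that a nonfinal run from $(B,Z)$ ends at basis $B'$ with contact set $D$. Suppose that a run from $(B',Z')$, where $Z'\supset Z\cup D$, has contacts $l_1,\dots,l_{200}$. Then, for some $\nu$,*
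$$\operatorname{st}(l_\nu;B,Z'\cup\{l_1,\dots,l_{\nu-1}\})>K^{1/8}.$$

*Proof.* Let $x,i,J,y$ belong to the end of the first run. Take $z\in V_{Z\cup D}$ with $\|A_{B'}z\|=\|A_Jz\|\le1$. For $h\in B\setminus Z$, the definition of $\varphi_h$ gives
$$|a_h^\top z|\le|\tau^\top A_Jz|+|a_i^\top z|.$$
If $a_i^\top z=0$ and $y^\top A_Jz=0$, then (T2) gives $\|A_Bz\|\le\sqrt n\,K^{2/3}\le K^{3/4}$.

For general $z$, we claim that $|a_i^\top z|\le K^{12}$. Otherwise, take $q=x+s_i(x)z/(a_i^\top z)$. Then $s_i(q)=0$ and $s_h(q)=\varphi_h(q)$, so $\|s_{B\cup J}(q)\|\le\sqrt n\,K^{-9}s_i(x)$. This contradicts (T3). Consequently $\|A_Bz\|\le K^{13}$.

Consider the identity on $V_{Z'}$, from the norm $\|A_{B'}\cdot\|$ to the norm $\|A_B\cdot\|$. Its two largest singular values are at most $K^{13}$, and the rest are at most $K^{3/4}$.

By Gram–Schmidt, the product of the successive steepnesses of $l_1,\dots,l_{200}$ is the volume spanned by these functionals in the corresponding dual norm. Relative to $B'$, this volume exceeds $K^{200}$. Relative to $B$, it therefore exceeds $K^{200-26-148.5}>K^{25}$. One of the $200$ factors exceeds $K^{1/8}$. ∎

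### 3.3 Few facets need to be frozen

An *$(i,h)$-shear* adds multiples of $\ell_i$ to rows other than $i$, and multiples of $\ell_h$ to rows other than $i$ and $h$. It leaves the restriction of the program to $X_{\{i,h\}}$ unchanged. The following is our main technical estimate.

**Lemma 3.3.** *Fix $B,Z,i,h$. For every event $\mathcal E$ that is invariant under $(i,h)$-shears,*
$$\mathbb P\big(\mathcal E\cap\{(i,h)\text{ is bad for }(B,Z)\}\big)\le\eta\,\mathbb P(\mathcal E)+2e^{-M^2/3}.$$

For $1\le k\le d$, call a basis $B_0$ *$k$-optimal* if its vertex maximizes $c$ on some $F_U$ with $|U|\le k$. A *$k$-history from $B_0$* is a sequence of pairs of sets $(S_t,Y_t)$, $1\le t\le f\le k$, with one or two marked indices at each step. We require
$$Y_1\subset\dots\subset Y_f,\qquad |Y_f|\le k,\qquad \sum_{t=1}^f|S_t\triangle S_{t-1}|\le3k,\qquad S_0=B_0,$$
and that the indices marked at a step $t<f$ belong to $Y_{t+1}$.

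The set $U$ and a history can be encoded without naming $B_0$. It suffices to list $U$, the additions to $Y_t$, the changes to $S_t$, and the marks. There are at most $(5n)^{7k}$ such codes.

**Proposition 3.4.** *With probability $1-O(1/M)$, the following holds for every $k$ and every $k$-optimal $B_0$. If each marked pair of a $k$-history from $B_0$ lies in $B_0$ and is bad for its $(S_t,Y_t)$, then $f<k/k_0$.*

*Proof.* Fix a code with $f\ge k/k_0$, and let $W$ be its set of marked indices. If $B_0\supset W$ is optimal for $F_U$, then it is optimal for $F_{U\cup W}$. Call the latter event $\mathcal O(B_0)$.

Shears by the pair marked at step $t$ preserve $\mathcal O(B_0)$. They also preserve badness at all later steps, because that pair is then frozen. Applying Lemma 3.3 for $t=1,\dots,f$ gives
$$\mathbb P\big(\mathcal O(B_0)\text{ and all }f\text{ pairs are bad}\big)\le\eta^f\,\mathbb P(\mathcal O(B_0))+2fe^{-M^2/3}.$$
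The events $\mathcal O(B_0)$ are almost surely disjoint. Summing over $B_0$ therefore gives at most $M^{-10k}+2^{n+1}ne^{-M^2/3}$. A union bound over codes and $k$ completes the proof. ∎

**Proposition 3.5.** *With probability $1-O(1/M)$, if $P$ is nonempty and bounded, the following holds for every $k$ and every $k$-optimal $B_0$.*

1. *Suppose that a $k$-history from $B_0$ has $Y_t\subset S_t$ and $|S_t|=d+e_t$ with $e_t\ge1$. If its marks $l_t$ satisfy $\operatorname{st}(l_t;S_t,Y_t)>K^{1/8}$, then $\sum_te_t<k/10$.*
2. *If $k\le k_0$, then $\max_l\operatorname{st}(l;B_0,\emptyset)\le K^2$.*

*Proof.* Fix a code and $B_0$. Change variables from $(b,c)$ to $(v,s,y)$ through
$$b=Av+s,\qquad c=A^\top y,$$
where $s$ vanishes on $B_0$ and $y$ vanishes off $B_0$. The Jacobian is $\det(A_{B_0})^2$. Optimality of $B_0$ for $F_U$ becomes $s\ge0$ and $y_{B_0\setminus U}\ge0$. Given $(v,s,y)$, the density of $A$ is proportional to
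$$\det(A_{B_0})^2\exp\Big\{-\tfrac{M^2}{2}\big(\|A-\mathbb EA\|_F^2+\|Av+s-\mathbb Eb\|^2+\|A^\top y-\mathbb Ec\|^2\big)\Big\}.\tag{2}$$
By Lemma 3.1, we need only consider $\|v\|\le R$.

Let $\mathcal E_t$ be the event that $\operatorname{st}(l_t;S_t,Y_t)>K^{1/8}$ and that the projection of $a_{l_t}$ onto $V_{Y_t}$ has norm at most two. Let $w$ be the unit vector along this projection, and put $\xi=A_{S_t\setminus Y_t}w$. We may assume that $l_t\notin S_t$. Condition on everything in $A$ except $\xi$. This determines all later events $\mathcal E_{t'}$, since they concern only restrictions to subspaces of $V_{Y_t}\cap w^\perp$.

On $\mathcal E_t$, the vector $\xi$ is within $2K^{-1/8}$ of the subspace
$$H=A_{S_t\setminus Y_t}(V_{Y_t}\cap w^\perp),$$
which has codimension at least $e_t+1$. The Gaussian factor in (2) gives $\xi$ the precision matrix
$$M^2\big[(1+(w^\top v)^2)I+\tilde y\tilde y^\top\big],\qquad \tilde y=y_{S_t\setminus Y_t}.\tag{3}$$
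Project onto an $e_t$-dimensional subspace orthogonal to both $H$ and $\tilde y$. The projected Gaussian is isotropic, with standard deviation at least $1/(2MR)$. So the Gaussian probability of $\mathcal E_t$ is at most $(4MRK^{-1/8})^{e_t}$.

The determinant in (2) is affine in $\xi$, and any affine function $L$ of a Gaussian vector satisfies $\mathbb EL^4\le3(\mathbb EL^2)^2$. By Cauchy–Schwarz, the conditional probability of $\mathcal E_t$ under (2) is at most
$$\sqrt3\,(4MRK^{-1/8})^{e_t/2}\le K^{-e_t/20}.$$
Apply this for $t=1,\dots,f$ in turn. If $\sum_te_t\ge k/10$, all the events occur together with conditional probability at most $K^{-k/200}$. Summing over the disjoint optimality events, then over codes and $k$, proves the first claim.

For the second claim, repeat the argument with $S_1=B_0$, $Y_1=\emptyset$ and threshold $K^2$. Now $H$ has codimension one. Lemma 3.1 gives $\|y\|\le K$, so (3) gives standard deviation at least $1/(2MK)$ in every direction. The conditional probability is $O(\sqrt{M/K})$. We finish with a union bound over $U$ and $l$. ∎

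### 3.4 Algorithm for computing a monotone path

> **Algorithm 2: the pivot rule.**
>
> Perform phases until the current vertex is optimal on $P$. Each phase starts with $Z=\emptyset$ and repeats the following round.
>
> 1. Simulate $M^3$ independent runs from $(B,Z)$, where $B$ is the current basis.
> 2. If all fail, add the most frequently blamed pair to $Z$ and stay at the current vertex.
> 3. Otherwise, follow the path of a successful run. If it is final, end the phase. If it is nonfinal and ends at $B'$, set $Z\leftarrow Z\cup(B'\setminus B)$ and $B\leftarrow B'$.

Say that a round *errs* if it adds a pair that is not bad. The added pair was blamed at least $M^3/n^2$ times. By Chernoff's inequality, a round errs with probability at most $n^2e^{-M/6}$.

**Proposition 3.6.** *Assume the conclusions of Lemma 3.1 and Propositions 3.4 and 3.5. Consider a phase that starts at a $k$-optimal basis $B_0$, and suppose that no round errs. If $k\le k_0$, the phase reaches the optimum of $P$ in one round. If $k>k_0$, it reaches a $\lfloor k/2\rfloor$-optimal basis within $k$ rounds.*

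*Proof.* Let $k\le k_0$. By Proposition 3.4, no pair is bad for $(B_0,\emptyset)$, so some run succeeds. By Proposition 3.5(2), this run has no contacts. It therefore ends at the optimum of $P$.

Now let $k>k_0$. Write $B_1,B_2,\dots$ for the bases reached by successive nonfinal runs, and put $r_t=|B_t\setminus B_{t-1}|$. The set $Z$ is the disjoint union of the added pairs and the sets $B_t\setminus B_{t-1}$. Thus the unfrozen rows of the current basis always lie in $B_0$, and $\sum_t|B_t\triangle B_{t-1}|\le2|Z|$.

We show by induction that $|Z|\le k/2-200$. Assume that this holds before a round. This assumption makes each of the following three sequences a $k$-history.

*The added pairs.* These pairs, with the values of $(B,Z)$ at which they were chosen, satisfy the hypothesis of Proposition 3.4. Including the present round, they contribute fewer than $k/1000$ rows to $Z$.

*The latest nonfinal run.* Suppose that the round produces nonfinal run $t$, with contacts $l_1,\dots,l_{200}$. We claim that $r_t<k/10+200$.

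Put $Y=Z\cup\{l_1,\dots,l_{199}\}$. Because the last contact occurred, some row $l$ has $\operatorname{st}(l;B_{t-1},Y)>K^2$. Every row of $B_t\setminus B_{t-1}$ other than the contacts has steepness at most $K$ relative to $(B_{t-1},Y)$. If the claim fails, add $\lceil k/10\rceil$ of these rows to $B_{t-1}\cup Y$ to form $S$. Then
$$\operatorname{st}(l;S,Y)\ge K^2/\sqrt{1+nK^2}>K^{1/8}.$$
This one-step history contradicts Proposition 3.5(1).

*The earlier nonfinal runs.* For each $u<t$, apply Lemma 3.2 to runs $u$ and $u+1$. It supplies a contact of run $u+1$ whose steepness relative to $(B_{u-1},Y_u)$ exceeds $K^{1/8}$. Here $Y_u$ consists of the rows frozen before that contact, including the earlier contacts of its run. Mark this contact and put $S_u=B_{u-1}\cup Y_u$.

The marked row is frozen in all later runs. Also, $Y_u\supset B_u\setminus B_{u-1}$, so $|S_u|\ge d+r_u$. Proposition 3.5(1) gives $r_1+\dots+r_{t-1}<k/10$.

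After the round, we therefore have
$$|Z|\le k/1000+k/5+200\le k/2-200.$$
Every round except the last enlarges $Z$, so there are at most $k$ rounds. The last one ends at the optimum of $F_{Z\cup D}$, where $|Z\cup D|\le k/2$. ∎

*Proof of Theorem 2.1.* We first finish the normalized case. Every vertex basis is $d$-optimal. By Proposition 3.6, Algorithm 2 either errs or reaches the optimum within $2d+1$ rounds. An error has probability $O(n^3e^{-M/6})\le1/M$.

Each run makes $O(nK^2)$ pivots, and each pivot increases $c$. Steepnesses and the tests (T2) and (T3) are computed by solving linear systems and least squares problems. Thus, with probability $1-O(1/M)$ over the data, every vertex has a monotone path of length $O(n^2K^2)$. The algorithm finds one in time polynomial in $M$.

This conclusion is invariant under orthogonal changes of coordinates, a common positive scaling of the rows, and positive scaling of $c$. We use these invariances to return to the model of Section 2.1. Take $\|c\|=1$ and $M=\lceil Cn/(\sigma\gamma)\rceil$, with $C$ a large constant.

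Put $\rho=5n/\gamma$. Split the noise into two independent Gaussian parts, the second with standard deviation $\rho/M$. With probability at least $1-\gamma/4$, the rows have norm at most $\rho$ after the first part is added. Condition on that part and divide all rows by $\rho$. The normalized result then applies to the objective $c'=c+G/M$, where $G$ is an independent standard Gaussian vector.

Choose an orthogonal matrix $O$ that takes $c'/\|c'\|$ to $c$ and has $\|O-I\|\le2\|G\|/M$. The programs $(A,b,c')$ and $(AO^\top,b,c)$ are equivalent. Given $G$, the laws of $AO^\top$ and $A$ differ only in their means. Their total variation distance is at most $\sqrt n\,\|G\|/(\sigma M)$, which has expectation at most $n/(\sigma M)$. For large $C$, the exceptional probabilities sum to at most $\gamma$. ∎

## 4 Conclusion

A small Gaussian perturbation creates short monotone paths from all vertices of a polytope, and a pivot rule can find them. Our bound holds with high probability, for bounded feasible regions and an objective fixed in advance. Its exponent is very large, and we have not tried to reduce it. It would be useful to obtain a bound in expectation, logarithmic dependence on $n$, and an extension to unbounded polyhedra. The worst-case conjecture is not addressed here.

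## Appendix: Proofs of Results

The next lemma isolates the effect of one random shear on fixed data.

**Lemma A.1.** *Fix data in general position, sets $B,Z,D$ and $Y=Z\cup D$ as in Section 3.2, and a pair $(i,h)$. Write $\bar s_j$ for the given slacks. For $j\notin Y\cup\{i\}$, replace them by*
$$s_j=\bar s_j+\xi_j\bar s_i+\zeta_j\bar s_h .$$
*Here $\zeta_h=0$, and $\zeta=0$ if $h=i$. The remaining coefficients are independent and uniform on $[-\delta,\delta]$, where $\delta=1/Q$. Then the probability over $(\xi,\zeta,\theta)$ that one of (T1)–(T3) fails is at most $O(n\delta)+Q^{O(1)}K^{-1/6}$.*

*Proof.* All functions are restricted to $X=X_Y$, of dimension $m\ge1$, and all gradients to $V=V_Y$. Put $L=B\setminus Z$.

We can write $p=\sum_{j\in L}\bar\theta_j\bar s_j$. The map $\theta\mapsto\bar\theta$ preserves volume and moves at most two coordinates, each by $O(n\delta)$. At a cost of $O(n\delta)$ in total variation, we may therefore take $p=\sum_{j\in L}\theta_j\bar s_j$, with $\theta$ uniform and independent of $(\xi,\zeta)$.

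For $r=0,1,2$, let $\Omega_r$ be the box of outcomes given by
$$|\xi_j|,|\zeta_j|\le\delta(1+r/n),\qquad 1-r/n\le\theta_j\le2+r/n .$$
The outcome is uniform on $\Omega_0$, and $\operatorname{vol}\Omega_2=O(\operatorname{vol}\Omega_0)$.

Let $|z|=\|\bar A_Bz\|$ be the norm before the shear. On $\Omega_2$, it is within a factor two of $\|A_Bz\|$. For $\kappa\in\{K,K^2\}$, define the deterministic set
$$N=\{j\notin Y:\ |\bar a_j^\top z|\le3\kappa|z|\text{ for all }z\in V\}\supset L .$$
It contains every row outside $Y$ whose steepness after the shear is at most $\kappa$. Its rows satisfy
$$|a_j^\top z|\le4\kappa|z|\qquad(j\in N,\ z\in V).\tag{4}$$

Given $L\subset N'\subset N$, call an $m$-set $J\subset N'\setminus\{i\}$ *admissible for $N'$* if:

- the equations $s_J=0$ have a unique solution $x\in X$, and $s_{N'}(x)\ge0$;
- $|\bar s_j(x)|\le3s_i(x)$ for $j\in L$, and $4^{-M^2}\le s_i(x)\le4^{M^2}$;
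- equation (1) holds for some $\mu\in\mathcal I$ and $y\ge0$.

Every $\kappa$-vertex with leader $i$ gives a set that is admissible for $N$. Such a vertex also satisfies $|\bar s_j(x)|\le2s_i(x)$ for $j\in L$.

**Step 1: counting admissible sets.** We show that, for each fixed $\zeta$ and $N'$,
$$\text{the average number of admissible sets over }\Omega_1\text{ is at most }Q^{O(1)}\sqrt\kappa .\tag{5}$$

Fix $J$. By (4), we have $\sum_{j\in J}\nabla s_j=\sum_{j\in L}\alpha_j\nabla\bar s_j$, where the minimum norm solution satisfies $\|\alpha\|\le4\kappa n$. Add $\alpha/(4\kappa n^2)$ to $\theta$, and add $\delta/n$ to each $\xi_j$ with $j\in N'\setminus(J\cup\{i\})$.

Since $\alpha$ depends only on $\xi_J$ and $\zeta$, this is a volume-preserving injection of $\Omega_1$ into $\Omega_2$. It leaves $x$ unchanged. It takes an admissible $J$ to a *robust* one, meaning that in addition
$$y_j\ge\frac1{4\kappa n^2}\quad(j\in J),\qquad s_j(x)\ge\frac{\delta s_i(x)}{n}\quad(j\in N'\setminus J).$$
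It suffices to bound the number of robust sets in a single outcome.

Consider those with $s_i(x)\in[t,2t]$, and fix a witnessing $\mu$ for each. Their values of $p$ lie in an interval of length $O(nt)$. For two distinct sets, with witnesses $(x,\mu)$ and $(x',\mu')$, equation (1) gives
$$f_\mu(x)-f_\mu(x')\ge\Delta,\qquad f_{\mu'}(x')-f_{\mu'}(x)\ge\Delta,\qquad \Delta=\frac{\delta t}{4\kappa n^3}.$$
Thus $\mu\ne\mu'$. If $\mu<\mu'$, eliminating $c^\top(x'-x)$ yields
$$\big(p(x')-p(x)\big)\log(\mu'/\mu)\ge\Delta .$$
Order the sets by $\mu$ and apply Cauchy–Schwarz to consecutive pairs. Their number is at most $1+O(\sqrt{ntM^2/\Delta})$. Summing over the $O(M^2)$ dyadic values of $t$ proves (5).

Taking $\kappa=K^2$, Markov's inequality shows that (T1) fails with probability at most $Q^{O(1)}/K$. From now on, $\kappa=K$.

**Step 2: a change of variables.** Extend affine functions on $X$ linearly to the span of $X\times\{1\}$. Represent a point $x$ with $s_i(x)>0$ by $u=(x,1)/s_i(x)$. Then $u$ lies in the $m$-dimensional chart $\{s_i=1\}$, and its last coordinate is $\omega(u)=1/s_i(x)$.

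Fix $J$ and $j_0\in J$. Consider the outcomes in which $J$ is admissible with $y_{j_0}=0$. We use the coordinates
$$u,\quad \zeta,\quad (\xi_j)_{j\notin J},\quad (y_j)_{j\ne j_0},\quad \mu,\quad \theta^0,$$
where $\theta^0$ is the projection of $\theta$ onto the kernel of $\theta\mapsto\nabla p$. The outcome is recovered from (1) and from
$$\xi_j=-\bar s_j(u)-\zeta_j\bar s_h(u)\qquad(j\in J).$$

The Jacobian is a constant times a product of two determinants. The first is that of $(s_J,s_i)$, which is nonzero for an admissible set. The second is that of $c$ and $(\nabla s_j)_{j\in J\setminus\{j_0\}}$. If it vanishes, (1) confines $\theta$ to a null set. Where both are nonzero, the change of variables is injective. Their product is a polynomial of degree at most $3n$ in $(u,\zeta)$.

By the Markov brothers' inequality, the maximum of the absolute value of such a polynomial on a segment is $O(n^2)$ times its mean. This gives the following principle.

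Suppose that we fix some coordinates and partition the space of the others into parallel lines. Suppose that, on each line, a failure event lies in an interval of length $\lambda_1$. Suppose also that, when nonempty, it lies in a segment of length at least $\lambda_2$ whose points give outcomes in $\Omega_1$ with $J$ admissible, apart from zeros of the Jacobian. Then the volume of the failure event is at most $O(n^2\lambda_1/\lambda_2)$ times the volume in $\Omega_1$ on which $J$ is admissible. Summing over $J$ and $j_0$ and using (5), the total failure probability is at most
$$Q^{O(1)}\sqrt K\,\lambda_1/\lambda_2 .\tag{6}$$

**Step 3: the first inequality of (T2).** If $h=i$ or $h\in J$, then $\|\tau\|\le1$, so assume otherwise. The affine functions on $X$, modulo $\bar s_i$ and $\bar s_h$, form a space of dimension $m-1$. Hence there is a deterministic unit vector $g\in\mathbb R^J$ with
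$$\sum_{j\in J}g_j\bar s_j=g'\bar s_i+g''\bar s_h .$$
The function $\sum_jg_js_j$ lies in the same two-dimensional span and vanishes at $x$. It therefore equals $(g''+g^\top\zeta_J)\varphi_h$, and so
$$\tau=g/(g''+g^\top\zeta_J).$$

Let $w$ be the component of $g$ orthogonal to $y$. Failure means that $|g''+g^\top\zeta_J|<K^{-2/3}\|w\|$. Move $\zeta_J$ by $\lambda w/\|w\|$, keeping the other coordinates of Step 2 fixed. On this line, failure is confined to an interval of length $2K^{-2/3}$.

The move adds $\lambda w_j\varphi_h/\|w\|$ to $s_j$ for each $j\in J$. It changes neither the slacks at $x$ nor, since $w\perp y$, the right side of (1). Thus $\theta$ is unchanged, while $\xi_J$ moves by at most $2|\lambda|$. Starting from a failure, we remain in $\Omega_1$ with $J$ admissible for $|\lambda|\le\delta/(2n)$. By (6), the failure probability is at most $Q^{O(1)}K^{-1/6}$.

**Step 4: the second inequality of (T2).** Fix $\zeta$ and a dyadic $t$, and consider vertices with $s_i(x)\in[t,2t]$. The union over $t$, here and in Step 5, costs a factor $O(M^2)$.

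For any convex set $\mathcal C$, integration along lines parallel to $\mathbf 1$ gives
$$\mathbb P\big(\xi+[-\varepsilon,\varepsilon]\mathbf 1\text{ meets both }\mathcal C\text{ and its complement}\big)=O(n\varepsilon/\delta).\tag{7}$$
Let $\mathcal C$ consist of those $\xi$ for which some $x'\in X$ satisfies
$$s_N(x')\ge0,\qquad t\le s_i(x')\le2t,\qquad \|\bar s_L(x')\|_\infty\le4t .\tag{8}$$
In the chart, these constraints are jointly linear in $\xi$ and the point. Hence $\mathcal C$ is convex.

The vertex $x$ shows that $\xi\in\mathcal C$. By (7), after discarding an event of probability $Q^{O(1)}/K$, we also have $\xi-K^{-1}\mathbf 1\in\mathcal C$. So there is a point $x'$ satisfying (8) and
$$s_j(x')\ge t/K\qquad(j\in N).\tag{9}$$

Write $\tau=\alpha y+\tau'$, where $\alpha\in\mathbb R$ and $\|\tau'\|\le K^{2/3}$ by Step 3. We have $|\varphi_h(x')|\le8t$, and (4) gives $\|s_J(x')\|\le32nKt$. Evaluating $\varphi_h=\tau^\top s_J$ at $x'$, we find
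$$|\alpha|\,\|y\|_1\,t/K\le8t+32nK^{5/3}t .$$
It follows that $\|\tau\|\le K^3$.

**Step 5: condition (T3).** Keep $\zeta$ and $t$ fixed. On the hyperplane $\{s_i=0\}$, the slacks do not depend on $\xi$. Let $q_0$ minimize $\|s_B\|$ on this hyperplane, and put
$$\beta_j=s_j(q_0),\qquad N'=\{j\in N:\ |\beta_j|\le K^{-6}t\}.$$
Suppose that (T3) fails at $x$, with witness $q$. Then $\|A_B(q-q_0)\|\le4K^{-8}t$. By (4), we have $L\cup J\subset N'$. So $J$ is admissible for $N'$, and $\|\bar s_L(q_0)\|_\infty\le2K^{-6}t$. We distinguish two cases.

*Case I: $\|y\|_1\le K^4$.* In the coordinates of Step 2, move $u$ to $u+\lambda(q_0,1)$. At the same time, move $\xi_j$ to $\xi_j-\lambda\beta_j$ for $j\in N'\setminus(J\cup\{i\})$.

Then $\xi_J$ also changes by $-\lambda\beta_J$, and the values $s_j(u)$, $j\in N'$, stay fixed. By (1), the gradient of $p$ changes by $-\lambda(y^\top\beta_J)\nabla s_i$. Hence $\theta$ moves by at most $|\lambda|K^{-2}t$. The coordinate $\omega(u)$ increases by $\lambda$.

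Failures at this scale have $\omega\in[1/(2t),1/t]$. Starting from one, we remain in $\Omega_1$, with $J$ admissible for $N'$, throughout the range $\omega\in[1/(2t),K/t]$. By (6), this case has probability at most $Q^{O(1)}K^{-1/2}$.

*Case II: $\|y\|_1>K^4$.* Let $\mathcal C'$ consist of those $\xi$ for which some $x''\in X$ satisfies
$$s_{N'}(x'')\ge0,\qquad t/2\le s_i(x'')\le2t,\qquad \|\bar s_L(x'')\|_\infty\le5t,\qquad c^\top x''\ge c^\top q_0 .$$
This set is convex, as in Step 4. For any $x''$ obeying the third constraint, (1) gives
$$\mu\,c^\top(x''-q_0)=O(nt)-y^\top s_J(x'')+y^\top\beta_J .\tag{10}$$

Suppose that $\xi-K^{-1/2}\mathbf 1\in\mathcal C'$. A witness then has $s_j(x'')\ge K^{-1/2}t/2$ for all $j\in J$. This makes (10) negative, which is a contradiction.

On the other hand, take $x''=x-K^{-2}(x'-q_0)$, with $x'$ from (9). It obeys the second and third constraints. By (4), its slacks in $N'$ are at least $-20\sqrt n\,t/K$. They become nonnegative when $\xi$ is increased by $K^{-1/2}\mathbf 1$. By (9), the right side of (10) is at least
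$$\|y\|_1\,t\,(K^{-3}-2K^{-6})-O(nt)>0 .$$
Thus $\xi+K^{-1/2}\mathbf 1\in\mathcal C'$.

The set $\mathcal C'$ does not depend on $J$ or $\theta$. By (7), this case also has probability at most $Q^{O(1)}K^{-1/2}$. Adding the estimates from all steps proves the lemma. ∎

*Proof of Lemma 3.3.* Condition on $c$, on $\ell_i$, on the component of $\ell_h$ orthogonal to $\ell_i$, and on the components of the other rows orthogonal to both. This determines $\mathcal E$. The remaining coordinates are independent Gaussians with standard deviation $1/M$.

Outside an event of probability $2e^{-M^2/3}$, both $\ell_i$ and the revealed part of $\ell_h$ have norm at most two. The conditional mean of $\|\ell_h\|$ is then at most four.

Fix $D$ and apply the random shear of Lemma A.1, first with $\zeta$ and then with $\xi$. Each step translates some of the remaining Gaussian coordinates. Together they change the conditional law by $O(Mn\delta)$ in total variation. So the conditional probability, over the data and $\theta$, that one of (T1)–(T3) fails for this $D$ is at most $O(Mn/Q)+Q^{O(1)}K^{-1/6}$.

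Sum over $D$ and apply Markov's inequality. The conditional probability that the pair is bad is at most
$$2n^2(n+1)^{200}\big(O(Mn/Q)+Q^{O(1)}K^{-1/6}\big).$$
This is at most $\eta$, by the choice of $Q$ and then of $K$. ∎

*Proof of Lemma 3.1.* The bounds on $\|c\|$ and $\|\ell_j\|$ follow from Gaussian concentration. We also use an elementary fact. Let $\mathcal C$ be convex, and let $G$ have independent Gaussian coordinates with standard deviation $\rho$. Conditioning on all but one coordinate shows that, for either sign,
$$\mathbb P(G\in\mathcal C,\ G\pm\varepsilon\mathbf e_j\notin\mathcal C)\le\varepsilon/\rho .\tag{11}$$

If $P$ is nonempty and bounded, then $0\in\operatorname{conv}(a_j)$. Let $w$ be the average of the vectors $a_j-\mathbb Ea_j$. It has standard deviation $1/(M\sqrt n)$ and is independent of $(a_j-w)_j$. Apply (11) to $-w$ and $\operatorname{conv}(a_j-w)$. Outside an event of probability $O(1/M)$, all the points $\pm M^{-5}\mathbf e_j$ lie in $\operatorname{conv}(a_j)$. Every $x$ with $Ax\le3\cdot\mathbf 1$ then has $\|x\|\le R$. This proves the first claim.

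Given a basis and its rows, the slack of any other row at its vertex has density at most $M$. Given $A$ and $b$, the difference $c^\top(x-x')$ has density at most $M/\|x-x'\|$. Union bounds over the at most $n2^n$ slacks and edges prove the second claim. For the edges, we use that the slack bound implies $\|x-x'\|\ge2^{-2M-1}$.

For the third claim, fix $A$ and $U$. The set of $b$ for which $F_U\neq\emptyset$ is convex. Apply (11) with $\varepsilon=K^{-1/2}$, and take a union bound over $|U|\le k_0$. Outside an event of probability $1/M$, each such nonempty face remains nonempty when any one $b_j$ is changed by $\pm\varepsilon$.

Let $v$ be the optimum of $F_U$, with basis $B$ and multipliers $y=A_B^{-\top}c$. For $j\in B$, decrease $b_j$ by $\varepsilon\operatorname{sign}(y_j)$ and choose $x'$ in the resulting face. In terms of the original slacks,
$$\varepsilon|y_j|\le\sum_{l\in B}y_ls_l(x')=c^\top(v-x')\le4R .$$
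Hence $\|y\|\le4R\sqrt{nK}\le K$. ∎
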